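\documentclass[11pt]{amsart}
\usepackage{parskip,geometry,amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\newcommand\R{\mathbb{R}}
\newcommand\BC{\mathbf{C}}
\renewcommand\S{\mathcal{S}}
\newcommand\CE{\mathcal{E}}
\newcommand\CK{\mathcal{K}}
\newcommand\CZ{\mathcal{Z}}
\newcommand\EE{\mathbb{E}}
\newcommand\bw{\mathbf{w}}
\newcommand\bn{\mathbf{n}}
\newcommand\bd{\mathbf{d}}
\newcommand\ext{\mathrm{d}}
\newcommand\del{\partial}
\newcommand\spt{\operatorname{spt}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Lip{\operatorname{Lip}}
\newcommand\tr{\operatorname{tr}}
\renewcommand\div{\operatorname{div}}
\newcommand\Err{\mathrm{Err}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand\thethmx{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

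\title[Varifolds near Unsplittable Classical Cones]{The Structure of Codimension One Integral Varifolds near Unsplittable Classical Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\S_Q$ be the class of stable codimension one stationary integral varifolds without classical singularities of density $<Q$. Minter described these varifolds near classical cones of density $Q+1/2$, where parity excludes density gaps. We replace the restriction on the density by a condition on the cross-section of the cone: it must not split into a planar network whose junctions have density $\geq Q$. If the half-hyperplanes have multiplicity at most $Q$, we prove uniqueness of the tangent cone, and decay with every exponent $\alpha<1$, at all points of full density. If the multiplicities are less than $Q$, or equal to one, then a single point of full density excludes all density gaps, and the varifold is a real-analytic classical singularity. For $Q=1$ no stability is needed. In particular, if a stationary integral varifold has two hyperplanes crossing at an angle $\neq\pi/3$ as one tangent cone, then it is locally a sum of two smooth minimal hypersurfaces. This fails for the angle $\pi/3$.
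\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

The simplest non-flat tangent cones of a codimension one stationary integral varifold are the \emph{classical cones}, which consist of three or more half-hyperplanes with a common boundary. L.~Simon (\cite{Sim93}) showed that a stationary integral varifold close to a cone with three half-hyperplanes is a $C^{1,\alpha}$ perturbation of it. His method needs points of full density near every point of the axis, i.e., it needs the absence of \emph{density gaps}. Gaps occur as soon as there are four half-hyperplanes, since rescalings of Scherk's singly periodic surfaces are smooth and converge to pairs of planes.

For stable hypersurfaces, N.~Wickramasekera (\cite{Wic14}), extending the work of Schoen--Simon (\cite{SS81}), developed this method in the presence of multiplicity. Minter--Wickramasekera (\cite{MW24}) then described the varifolds in the class $\S_Q$ near hyperplanes and classical cones of density $Q$, and P.~Minter (\cite{Min21,Min22}) treated classical cones of density $Q+1/2$. There the number of half-hyperplanes is odd, and a topological argument excludes gaps. As is explained in \cite{Min22}, gaps are the obstacle at densities $\geq Q+1$.

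Later work on $\S_Q$ (\cite{KMW26,MS26}) concerns branch points of density $Q$. Classical cones of any density have been treated by Minter--Xiao (\cite{MX26}) and Wang--Zhang (\cite{WZ26}) for immersions which have a small non-immersed set and are stable across their self-intersections. Becker-Kahn (\cite{BK17}) handled gaps for two-valued Lipschitz graphs, and Bi (\cite{Bi26}) treats smooth surfaces in $\R^3$ having a pair of planes as a tangent cone at infinity. None of these results covers a general $V\in\S_Q$ near a classical cone of density $\geq Q+1$.

In this paper we go beyond density $Q+1/2$ without assuming anything about gaps. We first fix the classes of varifolds and of cones. Throughout, $n\geq2$ and $m=n-1$.

\textbf{Definition:} For an integer $Q\geq 2$, $\S_Q$ is the class of stationary integral $n$-varifolds in open subsets of $\R^{n+1}$ which have stable regular part, in the sense of \cite[$(\S2)$]{Min22}, and no classical singularity of density $<Q$. We let $\S_1$ be the class of \emph{all} stationary integral $n$-varifolds in open subsets of $\R^{n+1}$.

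Write $X=(x,y)\in\R^2\times\R^m$ and $r=|x|$. Let
$$\BC=\BC_0\times\R^m,\qquad \BC_0=\sum_{j=1}^N|\{t\bw_j:t>0\}|,\qquad \sum_{j=1}^N\bw_j=0,$$
be a stationary classical cone, of density $N/2$. The unit vectors $\bw_j\in\R^2$ are repeated according to multiplicity, and $q(\BC)$ denotes the largest multiplicity. Let $\bn_j$ be the rotation of $\bw_j$ by $\pi/2$.

A stationary integral $1$-varifold $\Gamma$ in $\R^2$ is a locally finite union of segments with multiplicity (\cite{AA76}). Its singular points are called \emph{nodes}, and the \emph{degree} of a node is twice its density.

\textbf{Definition:} Such a $\Gamma$ is a \emph{$Q$-network} if all its nodes have density $\geq Q$. It is \emph{asymptotic} to $\BC_0$ if its blow-downs converge to $\BC_0$. The cone $\BC$ is \emph{$Q$-unsplittable} if every $Q$-network asymptotic to $\BC_0$ is a translate of $\BC_0$.

We say that $V$ is \emph{$\epsilon$-close} to $W$ if $|\int f\,\ext\|V\|-\int f\,\ext\|W\||\leq\epsilon$ for all $f\in C^1_c(B_1)$ with $|Df|\leq1$. We write $V_{Z,s}$ for the image of $V$ under $X\mapsto(X-Z)/s$, and we set
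$$E^2:=\int_{B_1}\dist^2(X,\spt\|\BC\|)\,\ext\|V\|.$$

\begin{thmx}\label{thm:A}
Let $Q\geq1$, and let $\BC$ be $Q$-unsplittable with $q(\BC)<Q$ or $q(\BC)=1$. There is $\epsilon=\epsilon(n,Q,\BC)>0$ with the following property. Suppose $V\in\S_Q$ is $\epsilon$-close to $\BC$ and $\Theta_V(0)\geq N/2$. Then there are a real-analytic map $\gamma:B^m_{2/3}\to\R^2$ and real-analytic solutions $f_j$ of the minimal surface equation on $\Omega_j:=\{(t,y)\in B^n_{2/3}:t\geq\gamma(y)\cdot\bw_j\}$ such that:
\begin{enumerate}
\item[(i)] in $B_{1/2}$ we have $V=\sum_{j=1}^N|M_j|$, where the graphs $M_j:=\{(t\bw_j+f_j(t,y)\bn_j,y):(t,y)\in\Omega_j\}$ have the common boundary $\{x=\gamma(y)\}$;
\item[(ii)] in $B_{1/2}$ we have $\{\Theta_V\geq N/2\}=\{\Theta_V=N/2\}=\{x=\gamma(y)\}$;
\item[(iii)] $\|\gamma\|_{C^k}+\|f_j\|_{C^k}\leq C(n,Q,\BC,k)E$ for every $k$.
\end{enumerate}
\end{thmx}

Over a half-hyperplane of multiplicity $Q\geq2$ the varifold may have branch points. The next theorem allows this.

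\begin{thmx}\label{thm:B}
Let $\BC$ be $Q$-unsplittable with $q(\BC)\leq Q$, and let $\alpha\in(0,1)$. There are $\epsilon,C>0$, depending on $n,Q,\BC,\alpha$, with the following property. Suppose $V\in\S_Q$ is $\epsilon$-close to $\BC$ and $\Theta_V(0)\geq N/2$. Put $\CZ:=\{\Theta_V\geq N/2\}\cap B_{3/4}$. Then:
\begin{enumerate}
\item[(i)] at each $Z\in\CZ$ there is a unique tangent cone $\BC_Z$, it is classical of density $N/2$, and $V_{Z,s}$ is $CEs^\alpha$-close to $\BC_Z$ for $0<s\leq1/64$;
\item[(ii)] $\CZ\subset\{x=\gamma(y)\}$ for some $\gamma$ with $\|\gamma\|_{C^{1,\alpha}}\leq CE$;
\item[(iii)] if $\CZ$ meets $\R^2\times\{y\}$ whenever $|y|<2/3$, then Theorem \ref{thm:A}(i),(ii) hold with functions obeying $\sup|f_j|+\Lip f_j\leq CE$. Moreover, for each $z_0\in\Omega_j\cap\{t=\gamma\cdot\bw_j\}$ there is a vector $P$ with $|Df_j(z)-P|\leq CE|z-z_0|^\alpha$ for a.e.\ $z\in\Omega_j$.
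\end{enumerate}
\end{thmx}

For fixed $N$, the cones with $q(\BC)=1$ form a manifold of dimension $N-2$. ``Almost every'' below refers to this manifold.

\begin{thmx}\label{thm:C}
The following cones are $Q$-unsplittable:
\begin{enumerate}
\item[(i)] every cone of density $\leq Q+1/2$;
\item[(ii)] every sum of two distinct hyperplanes whose angle, taken in $(0,\pi/2]$, is not $\pi/3$;
\item[(iii)] almost every cone with $q(\BC)=1$ and density $\leq\max\{Q+1,\sqrt2\,Q-\frac13\}$;
\item[(iv)] almost every cone with $q(\BC)=1$ and $\max_i\sum_j|\bw_j\cdot\bn_i|<1$. These conditions define a non-empty open set at every integer density $\geq2$.
\end{enumerate}
\end{thmx}

\textbf{Remark:} At density $Q+1/2$ we always have $q(\BC)\leq Q$, and the hypothesis of Theorem \ref{thm:B}(iii) holds by the proof of \cite[Lemma 4.2]{Min22}. So Theorems \ref{thm:B} and \ref{thm:C}(i) reprove the regularity at the junction in \cite[Theorem A]{Min22}. They give every exponent $\alpha<1$ in place of some $\alpha(n,Q)$. \hfill$\blacktriangle$

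Four unit vectors in the plane with zero sum form two opposite pairs. So when $N=4$, opposite sheets in Theorem \ref{thm:A} join to form $C^1$, and hence analytic, minimal hypersurfaces. Taking $Q=1$ gives the following corollary.

\begin{thmx}\label{thm:D}
Let $V$ be any stationary integral $n$-varifold in an open subset of $\R^{n+1}$. Suppose that one tangent cone at $Z$ is $|P_1|+|P_2|$, where $P_1\neq P_2$ are hyperplanes whose angle is not $\pi/3$. Then near $Z$, $V$ is the sum of two transverse real-analytic minimal hypersurfaces.
\end{thmx}

\textbf{Remark:} Scherk's surfaces show that the hypothesis on $\Theta_V(0)$ cannot be dropped from Theorem \ref{thm:A}. Neither can unsplittability: Appendix \ref{app} gives a counterexample of density $Q+1$ for every $Q$, and shows that Theorem \ref{thm:D} is false at the angle $\pi/3$. Two questions are left open. When $q(\BC)=Q\geq2$ and the density is at least $Q+1$, we prove uniqueness and decay but do not exclude gaps. We also do not decide uniqueness of the tangent cone when $\BC$ splits or when $q(\BC)>Q$. \hfill$\blacktriangle$

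\subsection{Overview of Paper}

Section \ref{sec:prelim} lists the results which we quote, and Section \ref{sec:cones} proves Theorem \ref{thm:C}. In Section \ref{sec:core} we attach to each point of the axis the scale at which $V$ stops resembling $\BC$, and bound it by the tilt of $V$ along the axis. This bound replaces the absence of gaps in Simon's blow-up method, which we carry out in Section \ref{sec:blow-up}. Our excess refers to an axis rather than to a cone, so the successive fine blow-ups of \cite{Min21} are not needed. As in \cite{Min22}, we extend Almgren's frequency function to the boundary.

Section \ref{sec:gaps} excludes gaps. A gap carries a stress tensor $(\tr T)I+T$ with $T\geq0$, which is almost divergence free. (For Scherk necks, this corresponds to the balancing of forces along the neck, familiar from gluing constructions; see \cite{Kap11}.) This gives a Harnack inequality for the size of the gap, with a superlinear error. An iteration of De~Giorgi type then shows that the size is zero.

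\section{Preliminaries}\label{sec:prelim}

\subsection{Basic Notation and Definitions}

We write $B_s$ and $B'_s$ for balls in $\R^{n+1}$ and $\R^m$, and $B_s^+:=\{z=(t,y)\in\R\times\R^m:|z|<s,\ t>0\}$. Constants $C$ depend on $n,Q,\BC$ and on any subscript. The unit normal of $V$, defined a.e.\ up to sign, is $\nu=(\nu_x,\nu_y)$. We put $x\cdot\nu:=x\cdot\nu_x$, $\nu_r:=x\cdot\nu/r$, and
\begin{gather*}
\bd(V,W):=\sup\Big\{\int f\,\ext\|V\|-\int f\,\ext\|W\|:f\in C^1_c(B_8),\ |Df|\leq1\Big\},\\
\CE(V)^2:=\int_{B_8}\big(|\nu_y|^2+|x\cdot\nu|^2\big)\,\ext\|V\|.
\end{gather*}
By Allard's compactness theorem, $\bd(V_k,\BC)\to0$ implies varifold convergence in $B_8$. By mollification, Lipschitz vector fields may be used in the first variation formula. The field $fX$ gives
\begin{equation}\label{eq:drift}
s\frac{\ext}{\ext s}\int f\,\ext\|V_{Z,s}\|=-\int(X\cdot\nu)(\nu\cdot Df)\,\ext\|V_{Z,s}\|\qquad\text{for }f\in C^1_c.
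\end{equation}

\subsection{Known Regularity Results for the Class $\S_Q$}

For $Q=1$ the following is Allard's theorem (\cite{All72}). For $Q\geq2$, parts (a)--(c) come from \cite[Theorem 3.3]{Wic14} and \cite{MW24}, and are collected in \cite[Theorems 2.5, 2.6 and 2.8]{Min22}. Part (d) follows from the minimum distance theorem \cite[Theorem 3.4]{Wic14} and upper semicontinuity of density.

\begin{theorem}\label{thm:known}
Let $V_k\in\S_Q$ converge in an open set to a hyperplane $P$ with multiplicity $q\leq Q$. On each compact subset, for large $k$:
\begin{enumerate}
\item[(a)] $V_k$ is the sum of the graphs of Lipschitz functions $f^k_1\leq\dots\leq f^k_q$ over $P$. Their suprema and Lipschitz constants are at most a constant times the $L^2(\|V_k\|)$ norm of $\dist(\cdot,P)$ on a slightly larger set.
\item[(b)] Each $f_j^k$ is a smooth solution of the minimal surface equation on $\{f^k_1<f^k_q\}$. If $q<Q$ or $q=1$, this holds everywhere.
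\item[(c)] If the norms in (a) are $O(\epsilon_k)$ with $\epsilon_k\to0$, then a subsequence of $f^k/\epsilon_k$ converges locally uniformly and strongly in $W^{1,2}_{\rm loc}$. The limit has harmonic average. Its average-free part $f$ is harmonic on $\{f\neq0\}$ and obeys, as a distribution, the squash and squeeze identities
\begin{equation}\label{eq:ss}
\Delta|f|^2=2|Df|^2,\qquad \div\Sigma_f=0,\quad\text{where }\Sigma_f:=|Df|^2I-2\sum_jDf_j\otimes Df_j.
\end{equation}
\end{enumerate}
Furthermore:
\begin{enumerate}
\item[(d)] No sequence in $\S_Q$ converges in $B_1$ to a classical cone of density $<Q$.
\end{enumerate}
\end{theorem}

\section{Classes of Cones}\label{sec:cones}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\Gamma$ be a $Q$-network which is asymptotic to $\BC_0$ but is not a translate of it. It has a node, as otherwise it would consist of parallel lines. By the monotonicity formula, all nodes have degree $<N$.

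(i) We must have $N=2Q+1$, and every node has degree $2Q$. Some large circle crosses $\Gamma$ transversely in $N$ points, counted with multiplicity. Summing the degrees inside this circle shows that $N$ is even, a contradiction.

(ii) All nodes are triple junctions. A component containing a node has at least three ends, and any other component has at least two. So $\Gamma$ is connected, and the directions of its edges agree modulo $\pi/3$.

(iii), (iv) By Allard's theorem, $\Gamma$ is a finite graph with $N$ ends $\{p_j+t\bw_j:t>0\}$, where we insert vertices of degree two if necessary. We first show that, for almost every $\BC$, the lines containing the ends are concurrent.

Fix one of the countably many abstract graphs, with edge multiplicities $k_e$. Let $\ell_e$ be the lengths of the bounded edges. The function $\sum_ek_e\ell_e-\sum_j\bw_j\cdot p_j$ is homogeneous of degree one in the vertices, and stationarity says that it is critical with respect to them. Hence it vanishes at stationary configurations, and $\sum_j\dot\bw_j\cdot p_j=0$ along any smooth family of these. The stationary configurations form a semi-algebraic set, and so a finite union of manifolds. By Sard's theorem, almost every $\BC$ is a regular value of the projection from each of them to the manifold of cones. For such $\BC$, we get $\sum_jc_j\bn_j\cdot p_j=0$ whenever $\sum_jc_j\bn_j=0$. So there is $p\in\R^2$ with $\bn_j\cdot p_j=\bn_j\cdot p$ for all $j$.

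Translate so that $p=0$, and scale so that the farthest node lies on the unit circle. Outside the closed unit disk $\mathbb D$ we then have $\Gamma=\BC_0$, so that
\begin{equation}\label{eq:disk}
\int_{\mathbb D}\div_\Gamma Y\,\ext\|\Gamma\|=\sum_jY(\bw_j)\cdot\bw_j.
\end{equation}
We may take the farthest node to be $\bw_1$. Let $k$ be its degree. Its other $k-1$ edges make angles $\varphi_e\in(-\pi/2,\pi/2)$ with $-\bw_1$, where $\sum\cos\varphi_e=1$ and $\sum\sin\varphi_e=0$. Using approximations of $Y=\operatorname{sgn}(x\cdot\bn_1)\bn_1$ in \eqref{eq:disk} gives
$$\sum_j|\bw_j\cdot\bn_1|\geq\sum_e|\sin\varphi_e|\geq k-2\geq1,$$
which proves (iv).

Using approximations of $Y=(x-\bw_1)/|x-\bw_1|$ gives $k-1\leq\sum_{j\geq2}a_j$, where $a_j:=|\bw_j-\bw_1|/2$ and $\sum a_j^2=N/2$. For $Q=1$, (iii) follows from (i) and (ii). For $Q=2$ and $N=6$ we get $k\leq1+\sqrt{15}$, so $k=4$. Then two of the inward edges are opposite, which is impossible.

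Let $Q\geq3$, so that $k\geq6$. No $\varphi_e$ vanishes, and each sign occurs at least twice, since any four of the $|\sin\varphi_e|$ sum to at least $3$. Let $\bw_2,\bw_N$ be the neighbours of $\bw_1$. The components of $\R^2\setminus\spt\|\Gamma\|$ are convex, so $\cos\varphi_e\geq a_2$ on one side of $-\bw_1$ and $\cos\varphi_e\geq a_N$ on the other. Thus $a_2+a_N\leq1/2$, and
$$2Q\leq k\leq\tfrac32+\sqrt{N(N-3)/2}.$$
This fails both for $N\leq2Q+2$ and for $N\leq2\sqrt2\,Q-\frac23$.
\end{proof}

\section{Stopping Scales}\label{sec:core}

From now on $\BC$ is $Q$-unsplittable, $q(\BC)\leq Q$, and all varifolds lie in $\S_Q$. In this section they are defined on $B_8$. We fix a small $\omega=\omega(n,\BC)>0$. In an expression $C\omega$, the constant does not depend on $\omega$.

Call $V$ \emph{graphical} if $\|V\|(B_4)\leq\|\BC\|(B_5)$ and the following hold in $\{r<2,|y|<2\}$. The support of $V$ lies within distance $\omega$ of that of $\BC$, and the part of $V$ in $\{r>1/8\}$ is the sum of $N$ graphs $x\cdot\bn_j=f_j(x\cdot\bw_j,y)$, with $|f_j|\leq\omega$ and $\Lip f_j\leq\omega$. These graphs, ordered over each half-hyperplane, are the \emph{sheets} of $V$. Fix also a sufficiently small $\delta=\delta(\omega)>0$.

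\begin{defn}\label{defn:stop}
A pair $(Z,\rho)$ with $0\leq\rho\leq1/4$ is a \emph{stopping pair} for $V$ if:
\begin{enumerate}
\item[(a)] $V_{Z,s}$ is graphical for all $s>0$ with $\rho\leq s\leq1/4$;
\item[(b)] if $\rho>0$, then $\bd(V_{Z',\rho/2},\BC)>\delta$ for all $Z'\in Z+\R^2\times\{0\}$ with $|Z'-Z|\leq\rho$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{lem:stop}
If $\bd(V,\BC)$ is small, then for each $y\in B'_4$ there is a stopping pair $(Z(y),\rho(y))$ with $Z(y)\in B^2_1\times\{y\}$. As $\bd(V,\BC)\to0$, we have $\rho+r(Z)\to0$ uniformly over all stopping pairs with $|Z|\leq5$.
\end{lemma}

\begin{proof}
Put $s_k=2^{-k-2}$ and $Z_0=(0,y)$. Given $Z_k$, choose if possible $Z_{k+1}\in\R^2\times\{y\}$ with $|Z_{k+1}-Z_k|\leq s_k$ and $\bd(V_{Z_{k+1},s_{k+1}},\BC)\leq\delta$. If this is impossible, take $(Z,\rho)=(Z_k,s_k)$. If it is always possible, take $(\lim Z_k,0)$. By compactness $|Z_{k+1}-Z_k|/s_k$, and hence $|Z-Z_k|/s_k$, tends to $0$ uniformly as $\delta\to0$. So (a) follows from Theorem \ref{thm:known}.

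Suppose $V_k\to\BC$, with stopping pairs converging to $(Z,\rho)$. Passing to the limit in (a) gives $r(Z)\leq C\omega\rho$. If $\rho>0$, then (b) fails for large $k$, with $Z'$ on the axis.
\end{proof}

Unsplittability enters only through the next lemma.

\begin{lemma}\label{lem:limit}
Let $(Z_k,\rho_k)$ be stopping pairs for $V_k$ with $0<\rho_k\to0$, and put $W_k=(V_k)_{Z_k,\rho_k}$. Suppose that $\int_{B_R}|\nu_y|^2\,\ext\|W_k\|\to0$ for each $R$. Then a subsequence of $W_k$ converges to $\Gamma\times\R^m$, where $\Gamma$ is a $Q$-network which is not asymptotic to $\BC_0$.
\end{lemma}

\begin{proof}
By (a), a subsequence converges to a stationary integral varifold with $\nu_y=0$. This has the form $\Gamma\times\R^m$, and $\Gamma$ is a $Q$-network by Theorem \ref{thm:known}(d). If $\Gamma$ were asymptotic to $\BC_0$, it would be a translate of $\BC_0$. By (a) the translation would have length at most $C\omega$, and this contradicts (b).
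\end{proof}

We will use the following identity twice. Let $\phi,g$ be compactly supported, continuous, piecewise smooth functions of $(r,y)$. Assume that $g(0,\cdot)=0$, that $g_r=\phi$ for $r\leq\tau$, and that $V$ consists of $N$ sheets on the part of their supports where $r\geq\tau$. Then
\begin{equation}\label{eq:identity}
\int\phi\,\ext\|V\|-\int\phi\,\ext\|\BC\|=\int\Big[(\phi-g_r)(1-J)+\Big(g_r-\frac gr\Big)\nu_r^2-\frac gr|\nu_y|^2+\nu_r\,\nu_y\cdot D_yg\Big]\ext\|V\|,
\end{equation}
where $J=(1-\nu_r^2-|\nu_y|^2)^{1/2}$. Indeed, the first variation formula for the field $(gx/r,0)$ says that the last three terms integrate to $\int g_r\,\ext\|V\|$. Also $J$ is the Jacobian of $X\mapsto(r,y)$, so $\int(\phi-g_r)J\,\ext\|V\|=N\int\phi\,\ext r\,\ext y$.

Fix $\zeta=\zeta_0^2$, where $\zeta_0\in C_c^\infty(B'_1)$ equals $1$ on $B'_{1/2}$, and let $U=\{r<1,|y|<1\}$. For a stopping pair $(Z,\rho)$, set
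$$a(s)^2:=\int_U|\nu_y|^2\,\ext\|V_{Z,s}\|,\qquad b(s)^2:=\int_U\zeta(y)|x\cdot\nu|^2\,\ext\|V_{Z,s}\|.$$

\begin{lemma}\label{lem:ode}
For $s>0$ with $\rho\leq s\leq1/4$,
$$b(s)^2\leq C\Big(\frac\rho s\Big)^{3/2}+Ca(s)^2+C\int_\rho^s\Big(\frac\sigma s\Big)^{3/2}a(\sigma)^2\,\frac{\ext\sigma}\sigma.$$
\end{lemma}

\begin{proof}
Let $\phi=(1-r^2)_+\zeta$ and $G(s)=\int\phi\,\ext\|\BC\|-\int\phi\,\ext\|V_{Z,s}\|$. In \eqref{eq:identity} take $g=\zeta\cdot(r-r^3+r^2h(r))$ for $r\leq1$ and $g=0$ for $r\geq1$, where $h=\frac23r$ on $[0,\frac14]$ and $h=\frac29(1-r)$ on $[\frac14,1]$. Then $g_r=\phi$ for $r\leq\frac14$. For $r\geq\frac14$ we have $1-J=\frac12(1+O(\omega^2))(\nu_r^2+|\nu_y|^2)$. So the leading coefficient of $\nu_r^2$ is
$$\tfrac12\phi+\tfrac12g_r-g/r=-\zeta r^2\big(1-\tfrac12h'\big),\qquad\text{with }\tfrac23\leq1-\tfrac12h'\leq\tfrac{10}9.$$
Since $|D\zeta|^2\leq C\zeta$, Cauchy's inequality gives
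$$\tfrac12b^2-Ca^2\leq G\leq\tfrac65b^2+Ca^2.$$
On $U$ we have $\nu\cdot D\phi=-2\zeta\,x\cdot\nu+(1-r^2)\nu_y\cdot D\zeta$. So \eqref{eq:drift} gives
$$sG'\leq-\tfrac95b^2+Ca^2\leq-\tfrac32G+Ca^2.$$
Integrate from $\rho$ to $s$, using $|G|\leq C$.
\end{proof}

\begin{lemma}\label{lem:max}
If $\bd(V,\BC)$ is small, then each stopping pair with $|Z|\leq5$ and $\rho>0$ obeys $\rho\leq C\sup_{\rho\leq s\leq1/4}s\,a(s)^2$.
\end{lemma}

\begin{proof}
Otherwise there are $V_k\to\BC$ and stopping pairs with $a(s)^2\leq\rho_k/(ks)$ on $[\rho_k,1/4]$. By Lemma \ref{lem:stop}, $\rho_k+r(Z_k)\to0$. By Lemma \ref{lem:ode}, $b(s)^2\leq C\rho_k/s$. For fixed $R\geq1$, \eqref{eq:drift} gives
$$\bd\big((V_k)_{Z_k,R\rho_k},(V_k)_{Z_k,1/64}\big)\leq C\int_{R\rho_k}^{1/64}(a+b)(16s)\,\frac{\ext s}s\leq CR^{-1/2}.$$
So the network in Lemma \ref{lem:limit} is asymptotic to $\BC_0$, a contradiction.
\end{proof}

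\begin{lemma}\label{lem:offset}
Let $0<\tau<1/8$, and let $\bd(V,\BC)$ be small depending on $\tau$. Consider the cubes $K$ meeting $B'_1$ in a grid of cubes of diameter $\tau$. There are $\xi_K\in\R^2$, with $|\xi_K|\leq C_\tau\CE(V)$, such that
\begin{gather}
\sum_K\int_{\{r<\tau,\,y\in K\}}|(x-\xi_K)\cdot\nu|^2\,\ext\|V\|\leq C\tau^2\CE(V)^2,\label{eq:offset}\\
\int_{\{r<\tau,\,|y|<1\}}|x\cdot\nu|^2\,\ext\|V\|\leq C\int_{\{\tau/2<r<\tau,\,|y|<2\}}|x\cdot\nu|^2\,\ext\|V\|+C\tau^2\CE(V)^2.\label{eq:noncon}
\end{gather}
\end{lemma}

\begin{proof}
Let $\lambda$ be the projection to $\R^m$ of the measure $|\nu_y|^2\|V\|$ on $B_6$. Its mass $|\lambda|$ is at most $\CE(V)^2$, and tends to $0$ with $\bd(V,\BC)$. Let $\mathcal M\lambda$ be its maximal function. Lemma \ref{lem:max} gives $\rho(y)\leq C\mathcal M\lambda(y)$. So for the pair at $y$, Lemma \ref{lem:ode} gives $b(2\tau)^2\leq C(\mathcal M\lambda(y)/\tau)^{3/2}+CH(y)$, where
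$$H(y):=\frac{\lambda(B'_{2\tau}(y))}{\tau^n}+\int_0^{2\tau}\Big(\frac\sigma\tau\Big)^{3/2}\frac{\lambda(B'_\sigma(y))}{\sigma^n}\frac{\ext\sigma}\sigma,\qquad\int H\,\ext y\leq\frac{C|\lambda|}\tau.$$
By the weak $L^1$ estimate, each $K$ contains a point $y_K$ at which $\mathcal M\lambda\leq C_\tau|\lambda|$ and $H$ is at most three times its mean over $K$. Write $Z(y_K)=(\xi_K,y_K)$. Then $|\xi_K|<\tau$ by Lemma \ref{lem:stop}, so the left side of \eqref{eq:offset} is at most $C\tau^2|\lambda|+C_\tau|\lambda|^{3/2}$. This proves \eqref{eq:offset}.

The $\bn_j$ span $\R^2$, so $\tau^n|\xi_K|^2\leq C\int_{\{\tau/2<r<\tau,\,y\in K\}}|\xi_K\cdot\nu|^2\,\ext\|V\|$. Also $\|V\|(\{r<\tau,y\in K\})\leq C\tau^n$. The remaining claims now follow from \eqref{eq:offset}.
\end{proof}

\section{Boundary Regularity of Blow-Ups}\label{sec:blow-up}

We begin with the linear estimate needed over half-hyperplanes of multiplicity $Q$.

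\begin{lemma}\label{lem:linear}
Let $f\in L^2(B_1^+;\R^Q)$ be locally Lipschitz, harmonic on $\{f\neq0\}$, and obey \eqref{eq:ss}. Suppose that $\|f(t,\cdot)\|_{L^2}\to0$ as $t\downarrow0$. Then for every $c\in\R^Q$,
$$|D(f/t)|\leq C\|f-ct\|_{L^2(B_1^+)}\quad\text{a.e.\ in }B^+_{1/16}.$$
\end{lemma}

\begin{proof}
The function $|f|$ is subharmonic. Its mollifications in $y$ vanish continuously on $\{t=0\}$, so a barrier shows that $|f|/t$ is bounded on $B^+_{1/2}$. Regard $\theta=f/t$ as a function on $B^{n+2}_{1/2}\subset\R^3\times\R^m$, where $t$ is the distance to the axis $\{0\}\times\R^m$. Away from the axis, $\theta$ is harmonic where it is non-zero. With $M=|f|^2$ and $e=Dt$, in the variables $(t,y)$ we have
$$t^2\Sigma_\theta=\Sigma_f+\Big(\frac M{t^2}-\frac{M_t}t\Big)I+\frac{e\otimes DM+DM\otimes e}t-\frac{2M}{t^2}e\otimes e.$$
So \eqref{eq:ss} gives $t^{-1}\Delta(M/t)=2|D\theta|^2$ and $\div(t^2\Sigma_\theta)=2t|D\theta|^2e$. These are the identities \eqref{eq:ss} for $\theta$ in $\R^{n+2}$, away from the axis.

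The bounded function $|\theta|^2$ extends subharmonically across the axis. Test its Laplacian against a cut-off function times $1/\max\{t,\tau\}$, and let $\tau\downarrow0$. This shows that $|D\theta|^2/t$ is locally integrable in $\R^{n+2}$. Hence $\int_{\{t<\tau\}}|D\theta|^2=o(\tau)$ locally, and by cutting off at distance $\tau$ both identities extend across the axis. So Almgren's frequency function (\cite{Alm00}) of $\theta$ is monotone about every point.

Let $z\in B^{n+2}_{1/4}$ be a zero of $\theta$ off the axis. As $\theta$ is Lipschitz near $z$, the frequency there is at least $1$, unless $\theta\equiv0$. With subharmonicity, this gives $|\theta|\leq C\|\theta\|_{L^2}|\cdot-z|$ on $B_{1/5}(z)$. Hence $|c|\leq Cs\|\theta\|_{L^2}+C_s\|\theta-c\|_{L^2}$ for small $s$, and so $\|\theta\|_{L^2}\leq C\|\theta-c\|_{L^2}$.

Now take a point of $B^{n+2}_{1/16}$ off the axis, at distance $\ell>0$ from the off-axis zeros. The axis is removable for bounded harmonic functions, so $\theta$ is harmonic on the ball of radius $\min\{\ell,1/16\}$ about this point. If $\ell\geq1/16$, apply the gradient estimate to $\theta-c$. Otherwise $|\theta|\leq C\ell\|\theta-c\|_{L^2}$ on this ball, and we apply it to $\theta$. Finally, $D\theta=0$ a.e.\ on $\{\theta=0\}$.
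\end{proof}

The next estimate is a form of one due to Simon (\cite{Sim93}).

\begin{lemma}\label{lem:simon}
If $V$ is sufficiently close to $\BC$ in $B_1$ and $\Theta_V(0)\geq N/2$, then
$$\int_{B_{7/8}}\Big(|\nu_y|^2+\frac{|X\cdot\nu|^2}{|X|^{n+2}}\Big)\ext\|V\|\leq C\int_{B_{15/16}}\big(|x\cdot\nu|^2+r^2|\nu_y|^2\big)\,\ext\|V\|\leq CE^2.$$
\end{lemma}

\begin{proof}
In \eqref{eq:identity}, let $\phi$ be the square of a smooth non-increasing function of $|X|$, equal to $1$ on $B_{7/8}$ and supported in $B_{29/32}$. Let $g=\beta(r)\int_0^r\phi(\sigma,y)\,\ext\sigma$, where $\beta$ cuts off between $1/64$ and $1/32$. Then $|g_r-g/r|\leq Cr^2$ and $|D_yg|^2\leq Crg$. By the monotonicity formula, the left side of \eqref{eq:identity} is at least $C^{-1}\int_{B_{7/8}}|X\cdot\nu|^2|X|^{-n-2}\,\ext\|V\|$. Cauchy's inequality gives the first estimate.

For the second, the field $\psi^2(x\cdot\bn_j)\bn_j$ gives $\int\psi^2(1-(\nu\cdot\bn_j)^2)\,\ext\|V\|\leq4\int(x\cdot\bn_j)^2|D\psi|^2\,\ext\|V\|$. Take $\psi$ to be $r$ times a cut-off to a thin sector about the $j$th half-hyperplane within $B_1$. Outside slightly thinner sectors, use $r\leq C\dist(X,\spt\|\BC\|)$.
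\end{proof}

Away from the axis, we can describe the $j$th sheet by its polar angle $\theta_j(r,y)$ in $\R^2$. On this sheet, $\nu_r^2+|\nu_y|^2$ is comparable to $r^2|D\theta_j|^2$.

\begin{lemma}\label{lem:decay}
Let $0<\vartheta<1/300$. Suppose $\Theta_V(0)\geq N/2$ and that $\bd(V,\BC)+\CE(V)$ is small depending on $\vartheta$. Then $|D\theta_j|\leq C\CE(V)$ on $\{1/8<r<2,|y|<2\}$, and there is a rotation $\mathsf R$ with
$$|\mathsf R-I|\leq C\CE(V),\qquad\CE\big((\mathsf R_\#V)_{0,\vartheta}\big)\leq C\vartheta\,\CE(V).$$
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence of any sequence $V_k\to\BC$ with $0<\CE_k:=\CE(V_k)\to0$. For the rotation, the constants must not depend on the sequence.

\emph{Step 1: the blow-up.} Let $c_j^k$ be the mean of $\theta_j$ over $(\frac12,1)\times B'_1$. By Poincar\'e's inequality, $\theta_j-c^k_j=O(\CE_k)$ in $W^{1,2}_{\rm loc}((0,3)\times B'_3)$. Consider a half-hyperplane of multiplicity $Q\geq2$, with sheets $\theta_1\leq\dots\leq\theta_Q$, and put $g_k=c^k_Q-c^k_1$. By Theorem \ref{thm:known}(a), these sheets have local Lipschitz constants $O(g_k+\CE_k)$. If $g_k/\CE_k\to\infty$, it follows that $(\theta_Q-\theta_1)/g_k\to1$ locally uniformly, so each sheet is minimal by Theorem \ref{thm:known}(b). Otherwise we may assume $g_k=O(\CE_k)$. We then call the half-hyperplane \emph{collapsed}, and replace $c_1^k,\dots,c^k_Q$ by their average.

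Write the $j$th sheet as the graph of $f_j^k$ over the half-hyperplane whose direction $\bw_j^k$ has angle $c_j^k$. By Theorem \ref{thm:known} and elliptic estimates, $f^k/\CE_k$ is locally uniformly Lipschitz. This gives the bound on $D\theta_j$. A subsequence converges strongly in $W^{1,2}_{\rm loc}$ to $v:(0,3)\times B'_3\to\R^N$. On the $j$th sheet, $\nu_y/\CE_k\to-D_yv_j$ and $x\cdot\nu/\CE_k\to v_j-t\del_tv_j$. Hence
\begin{equation}\label{eq:vbound}
\int\big(|D_yv|^2+|v-t\del_tv|^2\big)\leq1.
\end{equation}
Split $v=v^a+v^f$, where $v^f$ is the average-free part over each collapsed half-hyperplane and is zero in the other components. Then $v^a$ is harmonic. Since $v-t\del_tv=-t^2\del_t(v/t)$, the inequalities of Hardy and Poincar\'e give $\|v^a\|_{L^2(B_1^+)}+\|v^f-ct\|_{L^2(B^+_1)}\leq C$ for some $c\in\R^N$.

\emph{Step 2: boundary conditions.} Let
$$\EE:=\{(\xi\cdot\bn_j)_{j=1}^N:\xi\in\R^2\}\subset\R^N,$$
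and let $\Pi$ be the orthogonal projection onto $\EE^\perp$. By \eqref{eq:offset}, $\int_{(\tau/2,\tau)\times B_1'}|\Pi(v-t\del_tv)|^2\leq C\tau^2$ for all small $\tau$. Integrating $\del_t(\Pi v/t)$ over dyadic intervals gives $\|\Pi v(t,\cdot)\|_{L^2(B_1')}=O(t^{1/2})$. Now $v^f$ is the projection of $v$ onto a subspace of $\EE^\perp$. So Lemma \ref{lem:linear} applies to $v^f$ over each collapsed half-hyperplane, and $\Pi v^a$ extends harmonically by odd reflection.

Next use the fields $\chi(r,y)e$, where $e\in\R^2$ and $\chi\in C^\infty_c(B_1^n)$ is independent of $r$ near $r=0$. For small $\tau$, the region within distance $2\tau$ of the axis contributes at most $C_\chi\int_{\{r<2\tau\}}|\nu_y|\,\ext\|V_k\|\leq C_\chi\tau^{1/2}\CE_k$ to the first variation. The part $\{t>\tau\}$ of the $j$th sheet contributes
$$-(e\cdot\bw_j^k)\int\chi(0,y)\,\ext y+(e\cdot\bn_j)\int_{\{t>\tau\}}Df^k_j\cdot D\chi+o(\CE_k).$$
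Hence $\sum_j\bw_j^k/\CE_k$ is bounded, and we may assume it converges to some $\mathbf b$. Letting $k\to\infty$ and then $\tau\downarrow0$ gives
$$\int\Big(\sum_jv^a_j\bn_j+\mathbf bt\Big)\Delta\chi=0.$$
In particular $|\mathbf b|\leq C$. By approximation, the identity holds for all $\chi$ which are even in $t$, so the bracket extends harmonically by even reflection. The sum $\sum_jv_j^a\bn_j$ determines the $\EE$-component of $v^a$. Therefore $\|v^a\|_{C^2(B^+_{1/2})}\leq C$ and $v^a(0,\cdot)\in\EE$.

\emph{Step 3: decay.} Lemma \ref{lem:simon} gives $\int_{B^+_{1/2}}|v^a-z\cdot Dv^a|^2|z|^{-n-2}<\infty$, so $v^a(0)=0$. Thus the linear part of $v^a_j$ at $0$ is $(Ay)\cdot\bn_j+c_jt$, for a linear map $A$ with $|A|\leq C$. By Step 2, $\tilde v_j:=v_j-(Ay)\cdot\bn_j$ obeys
$$|D_y\tilde v|\leq C|z|,\qquad|\tilde v-t\del_t\tilde v|\leq C|z|^2\qquad\text{on }B^+_{1/16}.$$
Let $\mathsf R_k$ be the exponential of $(x,y)\mapsto\CE_k(-Ay,A^Tx)$. Rotating by $\mathsf R_k$ replaces $v$ by $\tilde v$ in the limits of $\nu_y/\CE_k$ and $x\cdot\nu/\CE_k$. By \eqref{eq:noncon} and \eqref{eq:vbound}, the integral below does not concentrate at the axis. Hence
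$$\limsup_{k\to\infty}\CE_k^{-2}\int_{B_{16\vartheta}}\big(|x\cdot\nu|^2+r^2|\nu_y|^2\big)\,\ext\|(\mathsf R_k)_\#V_k\|\leq C\vartheta^{n+4}.$$
Apply Lemma \ref{lem:simon} at scale $16\vartheta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $E_*^2=\int_{B_{7/8}}(|\nu_y|^2+|x\cdot\nu|^2)\,\ext\|V\|$. This is small, and $E_*\leq CE$ by Lemma \ref{lem:simon}. Let $Z\in\CZ$. By upper semicontinuity of density, $r(Z)$ is small. The varifold $V^0=V_{Z,1/64}$ has $\CE(V^0)\leq C(E_*+r(Z))$. Lemma \ref{lem:decay} gives $\int_{B_{8\vartheta}}|x\cdot\nu|^2\,\ext\|V^0\|\leq C\vartheta^{n+2}\CE(V^0)^2$. As the $\bn_j$ span $\R^2$, it follows that $r(Z)\leq C\vartheta\CE(V^0)+C_\vartheta E_*$. Taking $\vartheta$ small, we get
\begin{equation}\label{eq:centre}
r(Z)+\CE(V^0)\leq CE_*.
\end{equation}
Now choose $\vartheta$ with $C\vartheta\leq\vartheta^\alpha$, and define $V^{k+1}=((\mathsf R_k)_\#V^k)_{0,\vartheta}$ using Lemma \ref{lem:decay}. Then $\CE(V^k)\leq\vartheta^{k\alpha}\CE(V^0)$, and \eqref{eq:drift} gives $\bd(V^{k+1},V^k)\leq C_\vartheta\CE(V^k)$. So every $V^k$ stays close to $\BC$, and the iteration continues. The products of the rotations converge to a rotation $\mathsf R_Z$, and
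\begin{equation}\label{eq:alldecay}
|\mathsf R_Z-I|\leq CE_*,\qquad\CE\big((\mathsf R_Z)_\#V_{Z,s}\big)\leq CE_*s^\alpha\quad\text{for }s\leq1/64.
\end{equation}
By \eqref{eq:drift}, $V_{Z,s}$ converges at this rate. The limit is a cone close to $\BC$ with an $m$-dimensional spine, which proves (i).

Let $Z'\in\CZ$ be near $Z$, and apply \eqref{eq:centre} and \eqref{eq:alldecay} to $(\mathsf R_Z)_\#V_{Z,2|Z-Z'|}$. We find that $Z'-Z$ lies within $CE|Z-Z'|^{1+\alpha}$ of the spine of $\BC_Z$, and that the spines of $\BC_Z$ and $\BC_{Z'}$ differ by at most $CE|Z-Z'|^\alpha$. Whitney's extension theorem gives (ii).

Finally, sum the bound on $D\theta_j$ in Lemma \ref{lem:decay} over dyadic scales. At points whose distances from $Z$ and from the spine through $Z$ are both comparable to $s$, the tangent planes of the $j$th sheet lie within $CEs^\alpha$ of the $j$th half-hyperplane of $\BC_Z$. Taking $s$ comparable to $|Z-Z'|$ shows that these half-hyperplanes are $C^{0,\alpha}$ in $Z$. Under the hypothesis of (iii), every point of the support off $\CZ$ is of this kind for the $Z$ in its own slice. Together with Theorem \ref{thm:known}(a) at unit scale, this proves (iii).
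\end{proof}

\section{Density Gaps}\label{sec:gaps}

We now assume $q(\BC)<Q$ or $q(\BC)=1$, so that every sheet is a smooth minimal graph. Let $\bd(V,\BC)$ be small, and choose stopping pairs as in the proof of Lemma \ref{lem:stop}. Define
$$\varrho(y):=\sup_{y'}\big(\rho(y')-|y-y'|\big),\qquad\mu(b):=\int_{B'_b}\varrho\,\ext y.$$
Then $\varrho\geq\rho$ and $\Lip\varrho\leq1$. Put $\CK=\{0<t\leq\varrho(y)\}$ and $\CK^*=\{0<t\leq8\varrho(y)\}$. Our aim is to show that $\varrho$ vanishes near a point of full density.

\subsection{A Lipschitz Junction}

We parametrise all sheets over one half-space, with a tangential correction similar to that used for triple junctions in \cite{DGK14}. Let $p:\R^N\to\R^2$ be the linear map which vanishes on $\EE^\perp$ and sends $(\xi\cdot\bn_j)_j$ to $\xi$. For an $\R^N$-valued function $u(t,y)$, set
$$\Lambda_ju:=u_j\bn_j+(p(u)\cdot\bw_j)\bw_j,\qquad\Phi_j(t,y):=(t\bw_j+\Lambda_ju(t,y),\,y).$$
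Let $L[u]$ be the sum of the varifolds parametrised by the $\Phi_j$. Call $u$ \emph{admissible} if $u(0,\cdot)\in\EE$. In that case all the $\Phi_j(0,y)$ equal $(p(u(0,y)),y)$.

The Jacobian $J_j$ and the unit normal $\nu^j$ of $\Phi_j$ are analytic functions of $Du$, and
$$J_j=1+p(\del_tu)\cdot\bw_j+\tfrac12|Du_j|^2+O(|Du|^3).$$
As $\sum_j\bw_j=0$, the area integrand is $F(P):=\sum_jJ_j(P)=N+\frac12|P|^2+O(|P|^3)$. We cut off the cubic remainder outside a small ball, so that $\sup|D^2F-I|$ is as small as we wish. We take $\omega$ so small that $F$ is unchanged for $|P|\leq C\omega$.

\begin{lemma}\label{lem:book}
There is an admissible $u$ on $(0,3)\times B'_3$ with $\Lip u\leq C\omega$ such that, in $\{r<5/2,|y|<3\}$,
$$V=\sum_j(\Phi_j)_\#|\{t>\varrho(y)\}|+V_c.$$
Here $V_c$ is a varifold carried by $\{|x-\gamma(y)|\leq2\varrho(y)\}$, where $\gamma=p(u(0,\cdot))$ obeys $|(\gamma(y),y)-Z(y)|\leq C\omega\varrho(y)$. For every admissible Lipschitz $\phi$ vanishing outside $B_2^+$,
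\begin{equation}\label{eq:EL}
\Big|\int DF(Du):D\phi\Big|\leq C\int_{\CK^*}|D\phi|.
\end{equation}
\end{lemma}

\begin{proof}
Write $Z(y)=(\gamma_0(y),y)$. Comparing Definition \ref{defn:stop}(a) at $y$ and $y'$ on a common scale gives
$$|\gamma_0(y)-\gamma_0(y')|\leq C\omega\big(|y-y'|+\varrho(y)+\varrho(y')\big).$$
Take a maximal set containing $\{\varrho=0\}$ whose distinct points obey $4|y-y'|\geq\varrho(y)+\varrho(y')$. On it $\gamma_0$ is $C\omega$-Lipschitz. Let $\gamma$ be a $C\omega$-Lipschitz extension. By maximality, $|\gamma-\gamma_0|\leq C\omega\varrho$.

Put $\sigma=(x-\gamma(y))\cdot\bw_j$. By Definition \ref{defn:stop}(a), the $j$th sheet is a graph $f_j$ over $\{\sigma>\varrho/2\}$, with $|Df_j|\leq\omega$ and $|f_j-\gamma\cdot\bn_j|\leq C\omega\sigma$. Let $\chi$ be a cut-off function equal to $0$ below $1/2$ and to $1$ above $3/4$. Then
$$\tilde f_j:=\gamma\cdot\bn_j+\chi(\sigma/\varrho)(f_j-\gamma\cdot\bn_j),$$
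extended by $\gamma\cdot\bn_j$, is $C\omega$-Lipschitz. The contraction principle solves the system $u_j=\tilde f_j(t+p(u)\cdot\bw_j,y)$, with $\Lip u\leq C\omega$. At $t=0$ the solution is $(\gamma\cdot\bn_j)_j$. Along $\Phi_j$ we have $\sigma=(1+O(\omega))t$, which gives the decomposition. The mass bound in Definition \ref{defn:stop}(a) gives
\begin{equation}\label{eq:coremass}
\|V_c\|\big(\R^2\times B'_{\varrho(y)/2}(y)\big)\leq C\varrho(y)^n,
\end{equation}
and $V_c$ has no mass over $\{\varrho=0\}$.

To prove \eqref{eq:EL}, take a Whitney partition of unity $\chi_i$ on $\{\varrho>0\}$, subordinate to balls $B'_{\varrho_i/10}(y_i)$ with $\varrho_i=\varrho(y_i)$. Let $e_i\in\EE$ be the mean of $\phi(0,\cdot)$ on the $i$th ball. Put $\bar\phi(y)=\sum\chi_ie_i$ on $\{\varrho>0\}$ and $\bar\phi=\phi(0,\cdot)$ elsewhere. Let $\tilde\phi$ equal $\bar\phi$ for $t\leq\varrho$ and $\phi$ for $t\geq2\varrho$, interpolated linearly in $t/\varrho$. Both functions are Lipschitz. The trace and Poincar\'e inequalities on the boxes $(0,4\varrho_i)\times B'_{\varrho_i/2}(y_i)\subset\CK^*$ give
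\begin{equation}\label{eq:whitney}
\int|D(\tilde\phi-\phi)|+\sum_i\varrho_i^n\sup_{\spt\chi_i}|D\bar\phi|\leq C\int_{\CK^*}|D\phi|.
\end{equation}
Let $Y$ be the ambient field $(p(\bar\phi(y)),0)$, cut off between $r=1$ and $r=2$. On the $j$th sheet, the Lipschitz field $(\Lambda_j\tilde\phi,0)-Y\circ\Phi_j$ vanishes for $t\leq\varrho$. The sheet is minimal for $t>\varrho$, so this field has zero first variation. Thus
$$\int DF(Du):D\tilde\phi=\delta L[u](Y)=\delta L[u](Y)-\delta V(Y).$$
The right side involves only $\CK$ and $V_c$. So \eqref{eq:coremass} and \eqref{eq:whitney} give \eqref{eq:EL}.
\end{proof}

For $b\in[1,2]$, let $u^b$ minimise $\int_{B_b^+}F(D\,\cdot\,)$ among admissible $W^{1,2}$ functions which equal $u$ on the spherical part of $\del B_b^+$. Put $\kappa=1/(2n)$.

\begin{lemma}\label{lem:compare}
Let $v=u-u^b$ and $\mu=\mu(b)$. For every Lipschitz $\psi\geq0$,
\begin{gather}
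\|Dv\|_{L^2}\leq C\mu^{1/2},\qquad\|v\|_{L^2}\leq C\mu^{1/2+\kappa},\label{eq:super}\\
\int_{B_b^+}\psi|Dv|^2\leq C\int_{\CK^*\cap B_b^+}\psi+C(\Lip\psi)\mu^{1+\kappa}.\label{eq:cacc}
\end{gather}
Moreover, $\|u^b\|_{C^k(B^+_{b-d})}\leq C_kd^{-C_k}$ for all $k$ and all $d\in(0,1/2]$.
\end{lemma}

\begin{proof}
We argue by perturbation, as in \cite{Mey63}. Consider admissible functions which vanish on the spherical boundary. Reflect their $\EE$-components evenly and their $\EE^\perp$-components oddly. For $1<\ell<\infty$, the Calder\'on--Zygmund estimate in a ball then gives $\|Dv\|_{L^\ell}\leq C_\ell\sup\int Dv:D\phi$, where the supremum is over such $\phi$ with $\|D\phi\|_{L^{\ell'}}\leq1$. By \eqref{eq:EL} and the equation for $u^b$,
$$\|Dv\|_{L^\ell}\leq C_\ell\sup|D^2F-I|\,\|Dv\|_{L^\ell}+C_\ell\,\mu^{1/\ell}\qquad\text{for }1<\ell\leq2.$$
Take $\ell=2$ and $\ell=2n/(n+1)$. With Sobolev's inequality, this gives \eqref{eq:super}. Testing the two equations with $\psi v$ gives
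$$\tfrac12\int\psi|Dv|^2\leq C\int|D\psi||v||Dv|+C\int_{\CK^*\cap B_b^+}\big(\psi|Dv|+|D\psi||v|\big),$$
and \eqref{eq:cacc} follows from \eqref{eq:super}.

The difference quotients of $u^b$ in $y$ solve linear systems with the same boundary conditions and with coefficients close to $I$. The same perturbation argument bounds them locally in $W^{1,2n}$, and the equation then controls $\del_t^2u^b$. So $u^b\in C^{1,1/2}$ up to $\{t=0\}$, and Schauder estimates give the higher derivatives. Each step loses a fixed power of $d$.
\end{proof}

\subsection{A Harnack Inequality for the Gap}

\begin{lemma}\label{lem:harnack}
There are $C_0$ and $K$ such that, for each $\vartheta\in(0,1/4)$, the following holds with some $\epsilon=\epsilon(\vartheta)>0$. Suppose $1\leq b-3d<b\leq2$, $\|u^b\|_{C^4(B^+_{b-d})}\leq\epsilon$ and $\mu(b)\leq\epsilon d^K$. Then
$$\mu(b-3d)\leq C_0d^{-4}\vartheta^{-n}\mu(\vartheta)+C_\vartheta d^{-K}\mu(b)^{1+\kappa}.$$
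\end{lemma}

\begin{proof}
Write $v=u-u^b$, $\mu=\mu(b)$ and $s=b-2d$. Let $\Err$ denote any quantity bounded by $C_\vartheta d^{-C}\mu^{1+\kappa}$. As $\varrho$ is Lipschitz, $\varrho\leq C\mu^{1/n}$ on $B'_b$. As $v$ is Lipschitz on $B^+_{b-d}$, \eqref{eq:super} gives $|v|\leq C\mu^\kappa$ there. We take $K\geq2n$, so that both bounds are much smaller than $d$. By \eqref{eq:super}, and by \eqref{eq:cacc} with $\psi=t$,
\begin{equation}\label{eq:errs}
\int_{B_b^+}\big(|v|^2+|v||Dv|+t|Dv|^2\big)=\Err.
\end{equation}
Define a measure $T$ on $B'_{b-3d/2}$, with values in the non-negative symmetric matrices, by
$$\int\psi\,\ext T:=\int\psi(y)\,\nu_y\otimes\nu_y\,\ext\|V_c\|+\sum_j\int_{\{\varrho<t<d/2\}}\psi(y)\,\big(J_j\,\nu^j_y\otimes\nu^j_y\big)(Dv)\,\ext z.$$
Note that the last integrand is evaluated at $Dv$, and not at $Du$.

\emph{Step 1: $\tr T$ is comparable to $\varrho$.} Let $\psi(y)\geq0$ vanish outside $B'_s$, with $\Lip\psi\leq C_\vartheta$. We claim that
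\begin{equation}\label{eq:comparable}
\int\psi\,\ext\tr T\leq C\int\psi\varrho+\Err,\qquad\int\psi\varrho\leq C\int\psi\,\ext\tr T+\Err.
\end{equation}
The first inequality follows from \eqref{eq:coremass} and \eqref{eq:cacc}.

For the second, we show that for each $\Lambda$ there are $R,c>0$ with the following property. Whenever $|y|<2$ and $0<\varrho(y)\leq2\rho(y)\leq c$, we have, with $\rho=\rho(y)$,
\begin{equation}\label{eq:alt}
\int_{B_{R\rho}(Z(y))}|\nu_y|^2\,\ext\|V\|\geq c\rho^n\qquad\text{or}\qquad\int_{(0,R\rho)\times B'_\rho(y)}|Du|^2\geq\Lambda\rho^n.
\end{equation}
If not, take counterexamples with $R\to\infty$ and $c\to0$, and rescale them by $\rho$. Lemma \ref{lem:limit} gives a limit $\Gamma\times\R^m$. Up to a translation, its sheets over $(3,\infty)\times B'_1$ are parametrised by a limit $u_\infty$ of the rescaled functions. This limit has energy at most $\Lambda$, so $u_\infty=o(t)$ as $t\to\infty$. Hence $\Gamma$ is asymptotic to $\BC_0$, a contradiction.

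Since $|Du-Dv|\leq\epsilon$, for small $\epsilon$ the two cases of \eqref{eq:alt} give, respectively,
\begin{equation}\label{eq:alt2}
\tr T(B'_{R\rho}(y))\geq c\rho^n/C,\qquad\int_{(0,R\rho)\times B'_\rho(y)}|Dv|^2\geq\Lambda\rho^n/4.
\end{equation}
For each $y_0\in B'_s$ with $\varrho(y_0)>0$, choose $y$ with $\rho(y)-|y-y_0|\geq\varrho(y_0)/2$. Then $\varrho(y_0)$ and $\varrho(y)$ are at most $2\rho(y)$. Also $\varrho\geq|\cdot-y_0|$ on the segment $[y_0,y]$. So $y\in B_b'$ and $|y-y_0|\leq\rho(y)\leq C\mu^{1/n}$, and one case of \eqref{eq:alt2} holds at $y$.

The numbers $\rho(y)$ are dyadic. Taking larger balls first, select a maximal disjoint family of balls $B'_{R\rho_i}(y_i)$ at points of the first kind. Separately, select such a family $B'_{\rho_l}(y_l)$ at points of the second kind. On $B_s'$ we then have
$$\varrho\leq2\sum_i\rho_i\mathbf 1_{B'_{3R\rho_i}(y_i)}+2\sum_l\rho_l\mathbf 1_{B'_{3\rho_l}(y_l)}.$$
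The oscillation of $\psi$ on these balls is at most $C_\vartheta R\mu^{1/n}$. So \eqref{eq:alt2} gives
$$\int\psi\varrho\leq C_\Lambda\int\psi\,\ext\tr T+\frac C\Lambda\int\psi|Dv|^2+\Err.$$
Fix $\Lambda$ large, independently of $\vartheta$, and absorb the second term using \eqref{eq:cacc}. This proves \eqref{eq:comparable}.

\emph{Step 2: the conservation law.} Let $\psi$ be as in Step 1, and let $\eta:\R^m\to\R^m$ obey $\|\eta\|_{C^4}\leq C_\vartheta$ and $|\eta|+|D\eta|\leq C_\vartheta\psi$. Write $\approx$ for equality up to an error bounded by $C_\vartheta\epsilon\int\psi\varrho+\Err$. We claim that
\begin{equation}\label{eq:law}
\int D\eta:\ext\big((\tr T)I+T\big)\approx0.
\end{equation}
Put $\bar x=x-p(u^b(0,y))$, and use the field
$$Y:=\beta(|\bar x|)\,\big(-(\div\eta)\bar x,\ \eta\big),$$
where $\beta$ cuts off between $d/8$ and $d/4$. Let $S(e)=|e|^2I+e\otimes e$. Where $|\bar x|<d/8$, every unit vector $\nu$ satisfies
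\begin{equation}\label{eq:div}
\div Y-\nu\cdot DY\nu=-S(\nu_y):D\eta+O\big(\epsilon|D\eta|+C_\vartheta|\bar x|\big).
\end{equation}

For a smooth admissible $h$ with small gradient, define $\phi[h]\in\R^N$ by the equations
$$\nu^j\cdot(\Lambda_j\phi[h],0)=\nu^j\cdot Y\circ\Phi_j,\qquad j=1,\dots,N,$$
where $\nu^j$ and $\Phi_j$ are those of $h$. The matrix of this linear system is close to $I$. At $t=0$, subtracting from $Y$ a vector tangent to the common boundary leaves a vector $(\xi,0)$. Hence $\phi[h]=(\xi\cdot\bn_j)_j$ there, and $\phi[h]$ is admissible. The field $Y\circ\Phi_j-(\Lambda_j\phi[h],0)$ is tangent both to the sheet and to its boundary. So the divergence theorem gives
\begin{equation}\label{eq:induced}
\delta L[h](Y)=\int DF(Dh):D\phi[h].
\end{equation}
Let $\phi=\phi[u^b]$. On the sheets of $u^b$, the function $\nu^j\cdot(\bar x,0)$ vanishes to second order at $t=0$, and $\nu^j_y=O(\epsilon)$ in $C^1$. Therefore
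\begin{equation}\label{eq:Dphi}
|D\phi|\leq C_\vartheta\epsilon\psi+C_\vartheta d^{-C}t.
\end{equation}
Now define
$$\mathcal G(h):=\delta L[u^b+h](Y)-\int DF(Du^b+Dh):D\phi=\int g(z,h,Dh)\,\ext z.$$
For $|h|\ll d$, the integrand vanishes unless $t<d/2$ and $|y|<s$. Let $h$ be smooth and admissible. By \eqref{eq:induced} and the equation for $u^b$,
$$\mathcal G(\sigma h)=\int\big(DF(Du^b+\sigma Dh)-DF(Du^b)\big):D\big(\phi[u^b+\sigma h]-\phi\big)=O(\sigma^2).$$
So the constant and linear terms of the Taylor expansion of $g$ in $(h,Dh)$ integrate to zero. By approximation, this holds also for $h=v$. Thus $\mathcal G(v)=\int g_2(z,v,Dv)$, where $g_2$ is the Taylor remainder. Moreover,
$$|g_2(z,h,P)-g_2((0,y),0,P)|\leq C_\vartheta d^{-C}\big(|h|^2+|h||P|+t|P|^2\big).$$
Put $g_0(y,P)=-\sum_j\big(J_jS(\nu^j_y)\big)(P):D\eta$, which vanishes to second order at $P=0$. By the computation of \eqref{eq:div} at $\bar x=0$, and by \eqref{eq:Dphi}, the function $P\mapsto g((0,y),0,P)-g_0(y,P)$ has $C^2$ norm at most $C_\vartheta\epsilon\psi$. Hence $|g_2((0,y),0,P)-g_0(y,P)|\leq C_\vartheta\epsilon\psi|P|^2$. Using \eqref{eq:cacc} and \eqref{eq:errs}, we obtain
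$$\mathcal G(v)\approx\int_{\{t<d/2\}}g_0(y,Dv).$$

We now compute $\mathcal G(v)$ in a second way. By \eqref{eq:EL} and \eqref{eq:Dphi}, $\int DF(Du):D\phi\approx0$. Also $\delta L[u](Y)=\delta L[u](Y)-\delta V(Y)$ involves only $\CK$ and $V_c$, on which $|\bar x|\leq C\mu^\kappa$. So \eqref{eq:coremass} and \eqref{eq:div} give
$$\mathcal G(v)\approx\int_\CK g_0(y,Dv)+\int S(\nu_y):D\eta\,\ext\|V_c\|.$$
Subtracting the two expressions proves \eqref{eq:law}.

\emph{Step 3: the test field.} Let $\varphi_0(\sigma)$ be smooth, non-increasing, constant near $0$, at most $C\vartheta^{-n}$, and equal to $\sigma^{-n}$ for $\sigma\geq\vartheta/2$. Take
$$\varphi(\sigma)=\varphi_0(\sigma)(s^2-\sigma^2)_+^5,\qquad\eta=\varphi(|y|)y,\qquad\psi=(s^2-|y|^2)^4_+.$$
Since $T\geq0$, $\varphi'\leq0$ and $m+1=n$,
$$D\eta:\big((\tr T)I+T\big)\leq(n\varphi+|y|\varphi')\tr T\leq\big(-C^{-1}\psi+C\vartheta^{-n}\mathbf 1_{B'_{\vartheta/2}}\big)\tr T.$$
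Combine this with \eqref{eq:law} and \eqref{eq:comparable}, the latter applied also to a cut-off function for $B'_{\vartheta/2}\subset B'_\vartheta$. We get
$$\int\psi\varrho\leq C\vartheta^{-n}\mu(\vartheta)+C_\vartheta\epsilon\int\psi\varrho+\Err.$$
Choose $\epsilon$ with $C_\vartheta\epsilon\leq1/2$, and note that $\psi\geq d^4$ on $B'_{b-3d}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

Let $Z\in B_{3/4}$ have $\Theta_V(Z)\geq N/2$. Apply Theorem \ref{thm:B} with $\alpha=1/2$, and replace $V$ by $(\mathsf R_Z)_\#V_{Z,1/100}$. Write $o(1)$ for quantities which tend to zero with the $\epsilon$ of Theorem \ref{thm:A}. By \eqref{eq:alldecay} and \eqref{eq:drift},
$$\bd(V_{0,s},\BC)=o(1),\qquad\CE(V_{0,s})^2\leq o(1)s\qquad\text{for }0<s\leq1.$$

\emph{Step 1: the gap near the origin.} Given $y$, put $s=\min\{1,4\max\{|Z(y)|,\rho(y)\}\}$. If $s>0$, then $(Z(y)/s,\rho(y)/s)$ is a stopping pair for $V_{0,s}$. So Lemma \ref{lem:stop} gives $\rho(y)+r(Z(y))\leq o(1)|y|$, and Lemma \ref{lem:max} gives $(\rho(y)/s)^n\leq C\CE(V_{0,s})^2$. It follows that
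$$\varrho(y)\leq o(1)|y|^{1+1/n},\qquad|u(z)|\leq o(1)|z|.$$
Put $\hat\mu(s)=s^{-n}\mu(s)$. Then $M:=\sup_{s\leq1/2}s^{-1/n}\hat\mu(s)=o(1)$.

For each $s\leq1$, Lemmas \ref{lem:compare} and \ref{lem:harnack} apply equally to $V_{0,s}$, $u(s\,\cdot)/s$ and $\varrho(s\,\cdot)/s$. Take $b=2$ and $d=1/3$. The comparison function is small in $L^2$ and bounded in every $C^k$, so it is small in $C^4$. Hence
$$\hat\mu(s)\leq81C_0\hat\mu(\vartheta s)+C_\vartheta\hat\mu(2s)^{1+\kappa}.$$
Fix $\vartheta$ with $81C_0\vartheta^{1/n}\leq1/2$. Then $M\leq\frac12M+CM^{1+\kappa}+C\mu(1)^{1+\kappa}$, and so
\begin{equation}\label{eq:origin}
\mu(\vartheta)\leq M\leq C\mu(1)^{1+\kappa}.
\end{equation}

\emph{Step 2: the gap closes.} Let $b_k=1+2^{-k}$, $d_k=2^{-k}/6$ and $\mu_k=\mu(b_k)$. Suppose the hypotheses of Lemma \ref{lem:harnack} hold for $(b_i,d_i)$ for all $i\leq k$, as they do for $k=0$. By \eqref{eq:origin}, $\mu_{i+1}\leq C^{i+1}\mu_i^{1+\kappa}$ for $i\leq k$. Since $\mu_0=o(1)$, this gives
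$$\mu_i\leq\mu_0^{(1+\kappa/2)^i}\qquad\text{for }i\leq k+1.$$
Interpolating between the $L^2$ bounds and the higher derivative bounds of Lemma \ref{lem:compare} gives
$$\|u^{b_{i+1}}-u^{b_i}\|_{C^4(B^+_{b_{i+1}-d_{i+1}})}\leq C^{i+1}\mu_i^{1/4}.$$
The sum of these terms over $i\leq k$ is $o(1)$, uniformly in $k$. So the hypotheses hold for $k+1$. By induction $\mu(1)=0$, that is, $\varrho\equiv0$ on $B'_1$.

\emph{Step 3: conclusion.} Over $B'_1$ we now have $V=L[u]$, and $u=u^1$ on $B_1^+$. So $u$ is a smooth solution of an analytic elliptic system whose boundary conditions are small perturbations of Dirichlet and Neumann conditions. It is therefore analytic up to $\{t=0\}$ (\cite[Section 6.7]{Mor66}; compare \cite{KNS78,Kru14}), and $\|u\|_{C^k(B^+_{1/2})}\leq C_k\|u\|_{L^2(B^+_{3/4})}$.

There is $C_1=C_1(\BC)$ such that $|u_j|=\dist(\Phi_j,\spt\|\BC\|)$ whenever $t\geq C_1|u(0,y)|$. For $t\leq2C_1|u(0,y)|$, the Lipschitz bound makes $|u(t,y)|$ comparable to $|u(0,y)|$. As $|\mathsf R_Z-I|\leq CE$, it follows that $\|u\|_{L^2(B^+_{3/4})}\leq CE$.

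The density of $V$ equals $N/2$ on the common boundary, and is at most $q(\BC)<N/2$ elsewhere. This proves the conclusions in a ball of fixed radius about $Z$. In particular, it provides points of density $N/2$ a fixed distance further along the axis in every direction. Starting from $Z=0$, finitely many repetitions cover $\{|y|\leq2/3\}$. Away from the axis we use Theorem \ref{thm:known}. The local descriptions agree because the sheets are ordered. \qed

\appendix
\section{A Density Gap at a Point of Density $Q+1$}\label{app}

It suffices to take $n=2$, since we can then multiply by $\R^{n-2}$. For small $z$ in the closed first quadrant of $\mathbb C$, let
$$(x_1,x_2,y)(z)=\operatorname{Re}\int_0^z2\zeta\Big(\sin\zeta-\frac i2\cos\zeta,\ -\frac{i\sqrt3}2,\ \cos\zeta+\frac i2\sin\zeta\Big)\ext\zeta.$$
The integrand is a null vector, so the image $M$ is minimal. As a function of $z^2$ the map is $C^1$, with linear part $(\frac12\operatorname{Im}z^2,\frac{\sqrt3}2\operatorname{Im}z^2,\operatorname{Re}z^2)$. So $M$ is a graph, and its tangent half-plane at $0$ has direction $(\frac12,\frac{\sqrt3}2)$.

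The imaginary axis is mapped to the negative $y$-axis. The real axis is mapped to a curve in $\{x_2=0,\ x_1\geq0,\ y\geq0\}$ with unit tangent $(\sin z,0,\cos z)$. Along this curve, the inward conormal of $M$ is $(\frac12\cos z,\frac{\sqrt3}2,-\frac12\sin z)$. The interior of $M$ lies in $\{x_1,x_2>0\}$.

Let $W$ be the sum of the four images of $M$ under $(x_1,x_2)\mapsto(\pm x_1,\pm x_2)$ and of the cusp in $\{x_2=0\}$ between the curve and its mirror image. Along the curve, the cusp has inward conormal $(-\cos z,0,\sin z)$. So the conormals cancel on both curves. By symmetry they also cancel on the negative $y$-axis, and hence $W$ is stationary near $0$. Its tangent cone at $0$ is a pair of planes at angle $\pi/3$, but $\Theta_W\leq3/2$ in $\{y>0\}$.

Finally, let $V=W+(Q-1)|\{x_2=0\}|$. Its regular part consists of minimal graphs, and so is stable. Its classical singularities have density $Q+1/2$ or $Q+1$, so $V\in\S_Q$. Its tangent cone at $0$ is classical, with density $Q+1$ and largest multiplicity $\max\{1,Q-1\}$. However, $\Theta_V\leq Q+1/2$ throughout $\{y>0\}$. So the rescalings of $V$ satisfy every hypothesis of Theorem \ref{thm:A} except unsplittability, and violate its conclusion.

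\begin{thebibliography}{KMW26}
\bibitem[AA76]{AA76} W.~K. Allard and F.~J. Almgren, Jr., \emph{The structure of stationary one dimensional varifolds with positive density}, Invent. Math. 34 (1976).
\bibitem[All72]{All72} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).
\bibitem[Alm00]{Alm00} F.~J. Almgren, Jr., \emph{Almgren's big regularity paper}, World Scientific, 2000.
\bibitem[Bi26]{Bi26} Y.~Bi, \emph{Minimal surfaces with density two at infinity}, arXiv:2611.08212.
\bibitem[BK17]{BK17} S.~Becker-Kahn, \emph{Transverse singularities of minimal two-valued graphs in arbitrary codimension}, J. Differential Geom. 107 (2017).
\bibitem[DGK14]{DGK14} D.~Depner, H.~Garcke and Y.~Kohsaka, \emph{Mean curvature flow with triple junctions in higher space dimensions}, Arch. Ration. Mech. Anal. 211 (2014).
\bibitem[Kap11]{Kap11} N.~Kapouleas, \emph{Doubling and desingularization constructions for minimal surfaces}, in Surveys in Geometric Analysis and Relativity, International Press, 2011.
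\bibitem[KMW26]{KMW26} B.~Krummel, P.~Minter and N.~Wickramasekera, \emph{A branch set stratification for stationary varifolds with epsilon-regularity}, arXiv:2606.01511.
\bibitem[KNS78]{KNS78} D.~Kinderlehrer, L.~Nirenberg and J.~Spruck, \emph{Regularity in elliptic free boundary problems I}, J. Analyse Math. 34 (1978).
\bibitem[Kru14]{Kru14} B.~Krummel, \emph{Regularity of minimal hypersurfaces with a common free boundary}, Calc. Var. Partial Differential Equations 51 (2014).
\bibitem[Mey63]{Mey63} N.~G. Meyers, \emph{An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations}, Ann. Scuola Norm. Sup. Pisa 17 (1963).
\bibitem[Min21]{Min21} P.~Minter, \emph{The structure of stable codimension one integral varifolds near classical cones of density $5/2$}, arXiv:2108.02614.
\bibitem[Min22]{Min22} P.~Minter, \emph{The structure of stable codimension one integral varifolds near classical cones of density $Q+1/2$}, arXiv:2210.04744.
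\bibitem[Mor66]{Mor66} C.~B. Morrey, Jr., \emph{Multiple integrals in the calculus of variations}, Springer, 1966.
\bibitem[MS26]{MS26} P.~Minter and S.~Stanbury, \emph{Area minimising hypersurfaces mod $p$ do not admit immersed branch points}, arXiv:2603.03100.
\bibitem[MW24]{MW24} P.~Minter and N.~Wickramasekera, \emph{A structure theory for stable codimension 1 integral varifolds with applications to area minimising hypersurfaces mod $p$}, J. Amer. Math. Soc. 37 (2024).
\bibitem[MX26]{MX26} P.~Minter and Z.~Xiao, \emph{An optimal regularity theory for immersed stable minimal hypersurfaces with small singular set}, arXiv:2605.05041.
\bibitem[Sim93]{Sim93} L.~Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993).
\bibitem[SS81]{SS81} R.~Schoen and L.~Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981).
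\bibitem[Wic14]{Wic14} N.~Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. 179 (2014).
\bibitem[WZ26]{WZ26} G.~Wang and X.~Zhang, \emph{Regularity of branched stable minimal immersed hypersurfaces}, arXiv:2607.29632.
\end{thebibliography}

\end{document}
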